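# Affine Springer fibres and the varieties attached to a positive braid

Claude

*Autonomous unpublished manuscript*

## 0. Introduction and statement of results

**0.1.** Let $G$ be a connected semisimple group over $\mathbf C$, with Lie algebra $\mathfrak g$, maximal torus $T$, Weyl group $W$ and flag variety $\mathcal B$. For $w\in W$ let $\mathcal O_w$ be the corresponding $G$-orbit in $\mathcal B\times\mathcal B$, and let $\hat w$ be the lift of $w$ to the braid monoid. For a positive braid $\beta=\hat w_1\cdots\hat w_p$ put
$$\mathfrak B_\beta=\{(g,B_1,\dots,B_{p+1})\in G\times\mathcal B^{p+1};\ (B_j,B_{j+1})\in\mathcal O_{w_j},\ B_{p+1}=gB_1g^{-1}\}.$$
Let $\mathfrak B_\beta(g)$ be the fibre over $g\in G$. The centralizer $Z_G(g)$ acts on it.

For $p=1$ these are the varieties whose orbit spaces Lusztig studied in [L1]. In [L2] he used them to define a map from conjugacy classes in $W$ to unipotent classes. That map is closely related to the Kazhdan–Lusztig map, which is defined by means of affine Springer fibres [KL], [Y]. This suggests that the two kinds of varieties are themselves related. We show that, after dividing by their symmetry groups, they have the same homotopy type.

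**0.2.** Let $\chi=(\chi_i):\mathfrak g\to\mathfrak t/W$ be the Chevalley map. Let $\gamma\in\mathfrak g((t))$ be regular semisimple and topologically nilpotent, with centralizer $T_\gamma\subset G((t))$. We take $\gamma$ to be convergent, which is no loss of generality (see 3.2).

As $t$ goes around a small circle, $\chi(\gamma(t))$ describes a loop in $\mathfrak t^{reg}/W$. The braid of this loop has a distinguished positive representative $\beta$, defined up to cyclic shift (see 1.1). Its image in $W$ is conjugate to the type $w$ of $T_\gamma$.

Let $\nu\in X_*(T)\otimes\mathbf Q$ and $s=\exp(2\pi i\nu)\in T$. Let $P_\nu$ be the parahoric subgroup attached to $\nu$, taken with the full reductive quotient $Z_G(s)$ (see 3.3). Let $\mathfrak p_\nu^+$ be the closed span of the spaces $t^k\mathfrak g_\alpha$ with $\alpha(\nu)+k>0$, where $\alpha$ is a root or $0$. The affine Springer fibre
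$$Sp_\nu(\gamma)=\{g\in G((t))/P_\nu;\ \mathrm{Ad}(g^{-1})\gamma\in\mathfrak p^+_\nu\}$$
is given its classical topology. We write $H\backslash\!\backslash V$ for a homotopy quotient and $\simeq$ for weak homotopy equivalence.

**Theorem 0.3.** *We have $T_\gamma\backslash\!\backslash Sp_\nu(\gamma)\simeq Z_G(s)\backslash\!\backslash\mathfrak B_\beta(s)$.*

Three cases deserve mention.

(a) For generic $\nu$ in the fundamental alcove, $Sp_\nu(\gamma)$ is the Springer fibre $Fl_\gamma$ in the affine flag variety, and $s$ is regular. We get $T_\gamma\backslash\!\backslash Fl_\gamma\simeq T\backslash\!\backslash\mathfrak B_\beta(s)$.

(b) For $\nu=0$ and $\gamma=t\gamma'$, the space $Sp_\nu(\gamma)$ is the Springer fibre $Gr_{\gamma'}$ in the affine Grassmannian. We get $T_{\gamma'}\backslash\!\backslash Gr_{\gamma'}\simeq G\backslash\!\backslash\mathfrak B_\beta(1)$.

(c) If $w$ is elliptic, then $T_\gamma$ has $|T^w|$ components, all contractible. So $Sp_\nu(\gamma)$ itself has the homotopy type of a regular covering of $Z_G(s)\backslash\!\backslash\mathfrak B_\beta(s)$ of degree $|T^w|$.

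The method also gives a result in which no quotient is taken.

**Theorem 0.4.** *The weak homotopy type of $Sp_\nu(\gamma)$ depends only on $\nu$ and on the root valuation stratum of $\gamma$.*

The strata are those of Goresky, Kottwitz and MacPherson [GKM], who expected the homology to be constant along them.

**Corollary 0.5.** *Let $f(t,y)=0$ be an irreducible plane curve germ, where $f$ is a Weierstrass polynomial of degree $n\ge2$ in $y$ whose roots have sum $0$. Let $\gamma'$ be its companion matrix and $\beta$ the braid of $t\gamma'$. Then the Jacobi factor (local compactified Jacobian) of the germ is weakly equivalent to $PGL_n\backslash\!\backslash\mathfrak B_\beta(1)$. Its homotopy type depends only on the Puiseux characteristic.*

Here $\beta$ is conjugate to the product of the braid of the link of the singularity with the full twist.

Let $\mathcal Z_\beta$ be the variety of pairs consisting of a point $(g,B_\bullet)\in\mathfrak B_\beta$ and a Borel subgroup whose unipotent radical contains $g$.

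**Corollary 0.6.** *We have $H^*_{T_\gamma}(Fl_\gamma,\mathbf Q)\cong H^*_G(\mathcal Z_\beta,\mathbf Q)$.*

**0.7.** A relation of this kind was proposed in type $A$ by Shende, Treumann and Zaslow [STZ], as a form of the conjecture of Oblomkov, Rasmussen and Shende [ORS]. For general $G$ it was proposed by Trinh, who introduced $\mathcal Z_\beta$ in [T].

For homogeneous $\gamma$, Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [BBMY] constructed Hitchin, de Rham and Betti moduli spaces. They compared the first two with $Fl_\gamma$ and conjectured a comparison with the third. In type $A$ the homogeneous case is accessible through [BB]. These approaches use a moduli space on $\mathbf P^1$ which a $\mathbf C^*$-action contracts onto the Springer fibre, and a general $\gamma$ has no such action.

Kivinen and Tsai [KT] showed that point counts for $GL_n$ depend only on root valuations. A statement of the same type for the cohomology of braid varieties of pure algebraic braids is in [JKLT].

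We do not compare the perverse and weight filtrations, as the full conjectures of [ORS] and [STZ] would require. Nor do we identify the covering in 0.3(c) with the covering defined in [L1, 0.2].

**0.8.** Our argument takes place on a disc. Donaldson's solution of the Dirichlet problem [D] turns a large multiple of a Higgs field into a harmonic map to the symmetric space of $G$. We show that the spectrum of the Higgs field is close to that of $\gamma$ exactly when this map is close, on a smaller disc, to the cone over a point of $\mathfrak B_\beta(s)$.

The idea of looking at harmonic maps on this scale comes from [KNPS] and [M]. Lemma 2.3(a) is a weak form of a theorem of Mochizuki. Lemma 3.3 is a topological counterpart of results in [BC].

**0.9. Notation.** Let $K$ be a maximal compact subgroup with $K\cap T$ maximal compact in $T$. Put $K^s=Z_K(s)$. Let $x\mapsto x^*$ be the adjoint defined by $K$, and put $\mathrm{Re}\,x=(x+x^*)/2$.

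Let $\mathfrak a=\mathrm{Re}\,\mathfrak t$. Fix a Borel subgroup $B_0=TN$, with simple roots $\alpha_i$ and open chamber $\mathfrak a^+$. For $A\in\mathfrak a$, its dominant conjugate is $A^+$.

For a dominant weight $\lambda$, let $V_\lambda$ be the simple module, with a $K$-invariant norm and a unit highest weight vector $e_\lambda$. Let $\lambda_i$ be a positive multiple of the $i$-th fundamental weight which is a character of $T$, and put $e_i=e_{\lambda_i}$.

We write $D_r=\{|z|<r\}$. We often consider sequences of objects along which a parameter $R$ tends to $\infty$. The index is suppressed, and $o(R)$, $O(R)$ refer to such a sequence.

## 1. Chains of Borel subgroups

**1.1.** Choose $m\ge1$ such that $m\nu\in X_*(T)$ and $\gamma$ splits over $\mathbf C((z))$, where $z^m=t$. Put $\zeta=e^{2\pi i/m}$. There is a convergent $\eta\in\mathfrak t[[z]]$ with
$$\chi(z\eta(z))=\chi(\gamma(z^m)),\qquad \zeta\eta(\zeta z)=w\eta(z).$$
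We work inside a small disc $\bar D_{r_0}$ in which no $\alpha(\eta)$ has a zero other than $0$. The function
$$\xi(z)=\mathrm{Re}\int_0^z\eta\,dz\in\mathfrak a$$
is harmonic, and $\xi(\zeta z)=w\xi(z)$.

Let $k_\alpha-1$ be the order of $\alpha(\eta)$ at $0$. In polar coordinates $\alpha(\xi)/r^{k_\alpha}$ is analytic in $(r,\theta)$. At $r=0$ it equals $c\cos(k_\alpha\theta+c')$ with $c\neq0$. So $\alpha(\xi)$ vanishes on $2k_\alpha$ arcs $\theta=\theta(r)$, analytic at $r=0$, and changes sign across each of them.

For small $r_0$, any two arcs obtained in this way are equal or disjoint in the punctured disc. Number them counterclockwise as $\Lambda_j:\theta=\theta_j(r)$, for $j\in\mathbf Z/n$. Let $\Omega_j$ be the region between $\Lambda_{j-1}$ and $\Lambda_j$, and define $v_j\in W$ by $\xi(\Omega_j)\subset v_j\mathfrak a^+$.

Let $J_j$ be the set of $i$ such that $\alpha_i(\xi^+)=0$ on $\Lambda_j$. Then $w_j:=v_j^{-1}v_{j+1}$ is the longest element of $W_{J_j}$. Multiplication by $\zeta$ shifts $j$ by $p=n/m$, and $w_{j+p}=w_j$. We define $\beta=\hat w_1\cdots\hat w_p$.

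This is the braid of the loop $\int_0^z\eta\,dz$ in $\mathfrak t^{reg}/W$. That loop is linearly homotopic to $z\eta(z)$, as one sees from the leading terms of the roots.

**1.2.** Write $z\prec z'$ if there is a $C^2$ path $c$ from $z$ to $z'$ along which both $\xi\circ c$ and its derivative stay in one and the same open chamber. Write $0\prec z'$ if $z\prec z'$ for points $z$ arbitrarily near $0$.

On $\Omega_j$ we use coordinates $(r,\tau)$, where $\theta=(1-\tau)\theta_{j-1}(r)+\tau\theta_j(r)$.

(a) *Let $z_j\in\Omega_j$ have coordinates $(r_*,1/2)$. Then $0\prec z_j$. There is $r'<r_*$ such that $0\prec z$ and $z\prec z_j$ for all $j$ and all $z\in\Omega_j\cap D_{r'}$.*

Let $\alpha$ be a root with $\alpha(\xi)>0$ on $\Omega_j$. Divide $\alpha(\xi)$ by the functions $\sin((\theta-\theta_i(r))/2)$ belonging to its arcs. On $[0,2\pi]$, the function $\sin(x/2)$ is $x(2\pi-x)$ times a positive analytic function. Hence
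$$\alpha(\xi)=r^{k_\alpha}E(r,\tau)\prod_l\big((1-\tau)a_l(r)+\tau b_l(r)\big),$$
where $E>0$ is analytic on $[0,r_0]\times[0,1]$ and $a_l,b_l\ge0$ are analytic.

An analytic germ $a\ge0$ satisfies $a'\ge-Ca$ for small $r>0$. So $r\partial_r\log\alpha(\xi)\ge1/2$ if $r_0$ is small. Moreover $\partial_\tau\log\alpha(\xi)$ is $\ge-C$ for $\tau\le1/2$ and is $\le C$ for $\tau\geq1/2$.

Thus $\alpha(\xi)$ has positive derivative along any outward path on which $\tau$ is constant, or moves towards $1/2$ with $|d\tau/d\log r|\le1/(4C)$. This proves (a).

**1.3.** Let $\mathbf B=(B_j)\in\mathcal B^n$. Write $B_j=k_jB_0k_j^{-1}$ with $k_j\in K$. Let $Z\subset\mathcal B^n$ be the compact set defined by
$$\mathbf Ck_je_i=\mathbf Ck_{j+1}e_i\qquad\text{for all }j\text{ and all }i\notin J_j.$$
Fix a regular dominant weight $\lambda$ and representatives $\dot w_j\in K$. Put
$$\delta_j(\mathbf B)=|\langle k_je_\lambda,k_{j+1}\dot w_je_\lambda\rangle|,\qquad\delta=\prod_j\delta_j.$$
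These functions are Lipschitz and semi-algebraic.

For $\mathbf B\in Z$, the element $k_{j+1}^{-1}k_j$ lies in the Levi subgroup of type $J_j$. It lies in the big cell of that subgroup exactly when $\delta_j\ne0$. Hence
$$X^\sharp:=Z\cap\{\delta>0\}=\{\mathbf B;\ (B_j,B_{j+1})\in\mathcal O_{w_j}\text{ for all }j\}.$$
The variety $X:=\mathfrak B_\beta(s)$ is the fixed locus in $X^\sharp$ of the automorphism $\sigma:(B_j)\mapsto(s^{-1}B_{j+p}s)$.

**1.4.** (a) *The morphism $\mathfrak B_\beta\to G$ is smooth, and $X^\sharp$ is smooth.*

Extend $(g,B_\bullet)\in\mathfrak B_\beta$ to a sequence with $B_{j+p}=gB_jg^{-1}$ for $j\in\mathbf Z$. Let $\mathfrak n_j$ be the nilradical of $\mathrm{Lie}\,B_j$. The conormal space of $\mathcal O_{w_j}$ at $(B_j,B_{j+1})$ is $\{(x,-x);\ x\in\mathfrak n_j\cap\mathfrak n_{j+1}\}$. So if the equations of $\mathfrak B_\beta(g)$ are not transversal, there is a nonzero $x\in\bigcap_j\mathfrak n_j$ fixed by $g$.

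For $z\in\Omega_j$, let $f(z)$ be the maximum of $-\alpha(\xi(z)^+)$ over the roots $\alpha$ occurring in $\mathrm{Ad}(h^{-1})x$, where $hB_0h^{-1}=B_j$. This does not depend on $h$, it is negative, and it is invariant under $\zeta$.

Choose $h$ so that also $h\dot w_j$ carries $B_0$ to $B_{j+1}$. Then on both sides of $\Lambda_j$, the function $f$ is the maximum of the same harmonic functions $-\alpha(v_j^{-1}\xi)$. So $f$ is subharmonic on the punctured disc and tends to $0$ at the origin. This contradicts the maximum principle.

The same argument with $g=1$ and $n$ in place of $p$ applies to $X^\sharp$.

**1.5.** Embed $\mathcal B$ as a $K$-orbit in a Euclidean space. We use the Łojasiewicz inequality and Hardt's triviality theorem [BCR, 2.6.7, 9.3.2].

(a) *There are $c,N>0$ such that every $\mathbf B\in\mathcal B^n$ with $\mathrm{dist}(\mathbf B,Z)<c\,\delta(\mathbf B)^N$ has a unique nearest point $\mathrm{pr}(\mathbf B)$ in $Z$, and this point lies in $X^\sharp$.*

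Indeed, consider the closure of the set of $\mathbf B$ for which the conclusion fails. It is compact and semi-algebraic, and by 1.4(a) it does not meet $X^\sharp$. On it, $\mathrm{dist}(\cdot,Z)=0$ implies $\delta=0$. The Łojasiewicz inequality gives (a).

The map $\mathrm{pr}$ is continuous and commutes with $K$ and $\sigma$. Since $\delta:X\to(0,1]$ is proper, Hardt's theorem gives:

(b) *For all small $c>0$, the compact set $X\cap\{\delta\ge c\}$ is a deformation retract of $X$.*

## 2. Harmonic maps

**2.1.** Let $\mathcal S=G/K$, with base point $o$. Define $\mu(go,g'o)\in\overline{\mathfrak a^+}$ by $g^{-1}g'\in Ke^{\mu}K$. Put $d=|\mu|$ and $\mu(x)=\mu(o,x)$.

If $x=ke^Ao$ with $k\in K$ and $A\in\mathfrak a^+$, we call $kB_0k^{-1}$ the *flag* of $x$.

For $v\in V_\lambda$ put $\|v\|_{go}=\|g^{-1}v\|$. The function $x\mapsto\log\|v\|_x$ is convex, and
$$\|v\|_x\le e^{\lambda(\mu(x,x'))}\|v\|_{x'}.$$

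In the following statements $A$ is dominant and $k,k'\in K$.

(a) *If $d(ke^Ao,k'e^Ao)=o(R)$, then the lines $\mathbf Cke_i$ and $\mathbf Ck'e_i$ are at distance at most $e^{-\alpha_i(A)+o(R)}$.*

(b) *If $b\in B_0$ has norm $e^{o(R)}$, then $d(be^Ao,e^Ao)=o(R)$. If $\mathrm{dist}(k,k')\le e^{-\alpha(A)}$ for all roots $\alpha$, then $d(ke^Ao,k'e^Ao)=O(1)$.*

(c) *If $\mu(x)=A+o(R)$ and $\|ke_i\|_x\le e^{-\lambda_i(A)+o(R)}$ for all $i$, then $d(x,ke^Ao)=o(R)$.*

For (a), apply $e^{-A}k^{-1}k'e^A$ to $e_i$. Every other weight of $V_{\lambda_i}$ is $\le\lambda_i-\alpha_i$. For (b), conjugate by $e^{-A}$.

For (c), take $k=1$ and write $x=e^{A'}ho$ with $A'\in\mathfrak a$ and $h\in N$. Then $\|e_i\|_x=e^{-\lambda_i(A')}$. Also
$$e^{\lambda_i(A')}\|h^*e_i\|=\|(e^{A'}h)^*e_i\|\le e^{\lambda_i(\mu(x))},\qquad\|h^*e_i\|\ge1.$$
Hence $A'=A+o(R)$ and $\|h^*e_i\|=e^{o(R)}$. The map $h^*\mapsto(h^*e_i)_i$ is a closed embedding of the opposite unipotent group. So $h$ has norm $e^{o(R)}$, and (c) follows.

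**2.2.** Let $u=go$ be a smooth map from a disc to $\mathcal S$. The skew-Hermitian part of $g^{-1}dg$ is a connection $\nabla$. Write the Hermitian part as $R\,\mathrm{Re}(\varphi\,dz)$.

The map $u$ is harmonic exactly when $\varphi$ is holomorphic for $\nabla$. In that case $\chi(\varphi)$ is a holomorphic function which depends only on $u$ and $R$. We call it the *spectrum* of $u$. For example, $ge^{R\xi}o$ is harmonic with spectrum $\chi(\eta)$, for any constant $g\in G$.

Conversely, let $\varphi$ be a holomorphic $\mathfrak g$-valued function. A metric $h$ solving Hitchin's equation for $\frac R2\varphi\,dz$ defines a flat connection. In a flat frame, $h$ becomes a harmonic map with spectrum $\chi(\varphi)$.

We use the following known facts.

(a) A continuous map from the boundary circle to $\mathcal S$ has a unique harmonic extension [H]. The distance between two harmonic maps is subharmonic, and so is a convex function of a harmonic map. In particular the extension depends continuously on the boundary values.

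(b) Let a Higgs bundle be given on a closed disc, with a smooth metric on the boundary. Then Hitchin's equation has a unique solution with these boundary values [D, Theorem 2], [LM, Proposition 2.1]. This is stated there for vector bundles, but the heat flow which produces the solution preserves a reduction to $G$. The linearized operator is a Laplacian plus a nonnegative term, so the solution depends continuously on the data.

(c) If $R\ge1$ and the spectrum is bounded by $C$ on $D_r$, then $|\varphi|$ is bounded on $D_{r'}$, for $r'<r$, by a constant depending only on $C,r,r'$. This is Simpson's estimate [S], [M, Proposition 2.1].

(d) There are constants $c_1,c_2>0$ with
$$\Delta|\varphi|^2=c_1|\nabla\varphi|^2+c_2R^2|[\varphi,\varphi^*]|^2.$$
This is the Bochner formula.

**Lemma 2.3.** *Let $u$ be harmonic on $D_r$, with spectrum tending uniformly to $\chi(\eta)$. Then $u$ is $O(R)$-Lipschitz on compact sets, and the following hold for points of $D_r$.*

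(a) *If $z\prec z'$ (we allow $z=0$), then $\mu(u(z),u(z'))=R(\xi(z')^+-\xi(z)^+)+o(R)$.*

(b) *Assume also that $d(u(0),o)=o(R)$, and that $0\prec z$, $z\prec z'$, $0\prec z'$. If $kB_0k^{-1}$ is the flag of $u(z')$, then $d(u(z),ke^{R\xi(z)^+}o)=o(R)$.*

The Lipschitz bound is 2.2(c). It reduces (a) to the case $z\ne0$. Let $c$ be a path as in 1.2.

Integrating 2.2(d) against a cutoff function shows that $|\nabla\varphi|^2+R^2|[\varphi,\varphi^*]|^2$ has bounded integral on compact sets. By Fubini's theorem, we can translate $c$ by at most $R^{-1/4}$ so that the integral of this function along $c$ is $O(R^{1/2})$. The translation changes $\mu$ by $o(R)$.

Use a $\nabla$-parallel frame along the translated path, and denote derivatives along it by a prime. Then $\|\varphi'\|_{L^2}=O(R^{1/4})$ and $\|[\varphi,\varphi^*]\|_{L^2}=O(R^{-3/4})$. Since $\varphi$ is bounded, it follows that $[\varphi,\varphi^*]\to0$ uniformly.

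In this frame $g^{-1}g'=RH$, where $H=\mathrm{Re}(\varphi c')$. A normal element with the same image under $\chi$ as $\eta(z)$ is $K$-conjugate to $\eta(z)$. By compactness, $H$ is therefore uniformly within $o(1)$ of a $K$-conjugate of $(\xi\circ c)'$.

So on $V_{\lambda_i}$ the largest eigenvalue of $H$ is
$$\ell=\lambda_i\big(((\xi\circ c)')^+\big)+o(1).$$
It is simple and is separated from the other eigenvalues by a fixed gap $\kappa>0$. Let $\Pi$ be its spectral projection.

The propagator of $v'=RHv$ has norm $e^{\lambda_i(\mu)}$, where $\mu$ is the vector distance to be computed. This norm is at most $e^{R\int\ell}$.

For the lower bound, start with $v$ in the image of $\Pi$, and put $x=\|v-\Pi v\|/\|\Pi v\|$. As long as $x\le1$ we have $x'\le-\kappa Rx+C|H'|$. By the Cauchy–Schwarz inequality, $x=O(R^{-1/2}R^{1/4})\to0$. Hence $(\log\|v\|)'=R(\ell+o(1))$. This proves (a).

We prove (b). By (a), $\mu(u(z))=R\xi(z)^++o(R)$, and likewise for $z'$. Therefore
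$$\|ke_i\|_{u(z)}\le e^{\lambda_i(\mu(u(z),u(z')))}\|ke_i\|_{u(z')}=e^{-R\lambda_i(\xi(z)^+)+o(R)}.$$
Now apply 2.1(c).

**Lemma 2.4.** *Let $u$ be harmonic on an open set. Assume that $d(u,ge^{R\xi}o)=o(R)$ uniformly there, for some $g\in G$ which may depend on $R$. Then the spectrum of $u$ tends locally uniformly to $\chi(\eta)$.*

We may assume that $g=1$. Write $u=he^Ao$ with $h$ valued in $N$ and $A$ valued in $\mathfrak a$. The logarithmic derivative of the frame $he^A$ is $dA+\omega$, where $\omega$ has values in $\mathrm{Lie}\,N$. The Iwasawa projection is Lipschitz, so $A-R\xi=o(R)$.

For dominant $\lambda$, the function $-\lambda(A)=\log\|e_\lambda\|_u$ is a Busemann function of $u$. Its Laplacian is a positive multiple of $\sum_{\alpha>0}\langle\lambda,\alpha\rangle|\omega_\alpha|^2$. Taking $\lambda$ regular and integrating against a cutoff function gives $\int|\omega|^2=o(R)$ on compact sets.

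The functions $\lambda_i(\xi-A/R)$ are subharmonic and tend uniformly to $0$. By Caccioppoli's inequality their gradients tend to $0$ in $L^2_{loc}$. Hence $\varphi\to\eta$ in $L^2_{loc}$ in this frame.

The functions $|\chi_i(\varphi)|^{2/\deg\chi_i}$ are subharmonic and bounded in $L^1_{loc}$. So the holomorphic functions $\chi_i(\varphi)$ form a normal family, and their only limit is $\chi_i(\eta)$.

## 3. Higgs fields on a disc

**3.1.** Let $\mathcal A_r$ be the algebra of functions which are continuous on $\bar D_r$ and holomorphic inside. Let $\mathcal D_r(\varepsilon)$ be the space of $\varphi\in\mathfrak g(\mathcal A_r)$ such that
$$\zeta\varphi(\zeta z)=\mathrm{Ad}(s)\varphi(z),\qquad|\chi(\varphi)-\chi(\eta)|\le\varepsilon.$$
Put $Y_r=\mathcal D_r(0)$.

Let $\mathcal H_r(\varepsilon)$ be the space of continuous maps $u:\bar D_r\to\mathcal S$ which are harmonic inside, have spectrum within $\varepsilon$ of $\chi(\eta)$, and satisfy
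$$u(\zeta z)=su(z),\qquad d(u(0),o)\le\varepsilon R.$$
This space depends on $R$. All these spaces carry the uniform topology and an action of $K^s$.

We *normalize* a map $u$ by applying the inverse of the positive Hermitian element of $G$ which carries $o$ to $u(0)$. That element commutes with $s$.

For $r'<r$ we define $K^s$-equivariant continuous maps
$$U:\mathcal D_r(\varepsilon)\to\mathcal H_{r'}(\varepsilon),\qquad\Phi:\mathcal H_r(\varepsilon)\to\mathcal D_{r'}(\varepsilon).$$

To obtain $U(\varphi)$, solve Hitchin's equation on $\bar D_{r'}$ with boundary value $o$. Pass to the flat frame which is standard at $0$, and normalize.

To obtain $\Phi(u)$, normalize $u$. Then express its Higgs field in the holomorphic frame on $\bar D_{r'}$ which is unitary on the boundary and positive Hermitian at $0$. This frame exists, is unique and varies continuously, by 2.2(b) with zero Higgs field.

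In both cases, uniqueness gives the required behaviour under $\zeta$.

(a) *The compositions $U\Phi$ and $\Phi U$ are homotopic to restriction maps, and $U$ commutes with restriction up to homotopy. The homotopies are $K^s$-equivariant and do not change the spectrum.*

Indeed, normalization is homotopic to the identity along a geodesic. Two solutions of Hitchin's equation for the same $\varphi$ are joined by interpolating their values on a circle along geodesics and applying 2.2(b). This deals with $U\Phi$ and with restriction.

Finally, $\Phi U(\varphi)=\mathrm{Ad}(g)\varphi$, where $g$ is holomorphic, $g(\zeta z)=sg(z)s^{-1}$, and $g(0)$ is a product of two positive Hermitian elements depending continuously on $\varphi$. We contract $g$ to $g(0)$ through $g(\tau z)$, and then contract the two factors to $1$.

**Lemma 3.2.** *Let $r'<r$ and $\varepsilon'>0$. There is $\varepsilon>0$ such that the restriction map $\mathcal D_r(\varepsilon)\to\mathcal D_{r'}(\varepsilon')$ is $K^s$-equivariantly homotopic to a map into $Y_{r'}$. The homotopy sends $Y_r$ into $Y_{r'}$ at all times.*

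First apply $\Phi U$ with $R=1$. By 2.2(c), both $|\varphi|_h$ and the curvature of $h$ are bounded on the resulting disc, independently of $\varphi$. In a faithful representation, $\Delta\log\mathrm{tr}\,h\ge-C$, and $h=1$ on the boundary. So $h$ is bounded. By 3.1(a), we may therefore assume that $\varphi$ is bounded by a fixed constant.

Let $e$ be the order at $0$ of $\prod_{\alpha>0}\alpha(\eta)$, and fix $N>2e$. In the space of equivariant polynomials of degree $<N$, consider the algebraic set defined by $\chi(\varphi)\equiv\chi(\eta)\bmod z^N$. It is a $K^s$-equivariant retract of a neighbourhood. This follows from [J], since all its fixed point sets are real algebraic.

As $\varepsilon\to0$, the bounded jets of our $\varphi$ approach this set uniformly. Retracting the jet changes $\varphi$ by a uniformly small polynomial, and does not change it if $\varphi\in Y_r$. We may thus assume that
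$$\chi(\varphi)=\chi(\eta)+z^Nb,$$
with $b$ small.

The matrix $M=z^e\,d\chi(\eta)^{-1}$ is holomorphic. The equation $\chi(\eta+z^{N-e}x)=\chi(\varphi)$ takes the form
$$x=Mb-z^{N-2e}MQ(z,x),$$
where $Q$ vanishes to second order at $x=0$. It has a unique small solution. Put $\eta_1=\eta+z^{N-e}x$.

The determinant of $d\chi(\eta_1)$ is $z^e$ times a unit. Hence
$$\eta-\eta_1=\sum_i c_i\,\mathrm{grad}\chi_i(\eta_1),$$
with $c_i$ small and holomorphic. For $z\ne0$, the element $\varphi(z)$ is conjugate to $\eta_1(z)$. So $\varphi+\sum_ic_i\,\mathrm{grad}\chi_i(\varphi)$ has spectrum $\chi(\eta)$.

The construction is canonical, hence equivariant, and it fixes the elements of $Y_r$. The last two modifications are small, so linear homotopies stay in $\mathcal D_{r'}(\varepsilon')$. The lemma follows.

The same formula justifies the convergence assumption in 0.2. A sufficiently high truncation of a formal $\eta$ replaces $\gamma$ by an element with the same centralizer and the same Springer fibres. That element is conjugate to a convergent one, by the vanishing of $H^1$ used in 3.3.

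**Lemma 3.3.** *We have $K^s\backslash\!\backslash Y_r\simeq T_\gamma\backslash\!\backslash Sp_\nu(\gamma)$. The restriction maps $Y_r\to Y_{r'}$ are weak equivalences.*

The substitution $g\mapsto(m\nu)(z)\,g(z^m)\,(m\nu)(z)^{-1}$ identifies $G((t))$ with the group of $g\in G((z))$ such that $g(\zeta z)=sg(z)s^{-1}$. By definition, $P_\nu$ corresponds to the elements without pole. The space $\mathfrak p^+_\nu$ corresponds to the equivariant elements of $z\mathfrak g[[z]]$. Write the image of $\gamma$ as $z\varphi_\gamma$.

Put $\mathcal M=\mathcal A_r[z^{-1}]$, with the inductive limit topology given by the order of the pole. Let $\mathcal G\subset G(\mathcal M)$ and $\mathcal P\subset G(\mathcal A_r)$ be the subgroups of equivariant elements. Let $\mathcal T$ be the centralizer of $\varphi_\gamma$ in $\mathcal G$. Put
$$\mathcal E=\{g\in\mathcal G;\ \mathrm{Ad}(g^{-1})\varphi_\gamma\in\mathfrak g(\mathcal A_r)\}.$$

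Translates of the big cell give local sections by Laurent polynomial loops. So $\mathcal E\to Sp_\nu(\gamma)$ is a principal $\mathcal P$-bundle. The group $\mathcal P$ retracts onto $Z_G(s)$, hence onto $K^s$. We show:

(a) *The map $\mathcal E\to Y_r$, $g\mapsto\mathrm{Ad}(g^{-1})\varphi_\gamma$, is a principal $\mathcal T$-bundle.*

We first diagonalize. Let $\varphi_0$ be $\varphi_\gamma$ or an element of $Y_r$. In the second case, let $\varphi\in Y_r$ vary near $\varphi_0$; in the first, let $\varphi=\varphi_0$.

Choose a basis of $X^*(T)$ consisting of dominant weights $\lambda$. For $z\neq0$, let $\Pi_\varphi(z)$ be the projection of $V_\lambda$ onto the line $\mathbf Cge_\lambda$ along the other weight spaces of $gTg^{-1}$, where $\mathrm{Ad}(g)\eta(z)=\varphi(z)$. It is a polynomial in $\varphi(z)$ and $\eta(z)$, divided by a power of $\prod\alpha(\eta(z))$.

Choose a Laurent polynomial vector $v$ and covector $v^*$ such that $v^*(\Pi_{\varphi_0}v)$ has no zero on $|z|=r$. By the argument principle, the number of zeros $z_l$ of $\Pi_\varphi v$ in the punctured disc is bounded, and so is its order at $0$. These are zeros of a section of a line bundle. They move continuously with $\varphi$, except that they may enter or leave through $0$. Hence
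$$v_{\varphi,\lambda}=\Pi_\varphi v\Big/\prod_l(1-z_l/z)$$
is continuous in $\varphi$. It has no zero in the punctured disc and has bounded order at $0$.

The conditions $\mathrm{Ad}(g)\eta=\varphi$ and $ge_\lambda=v_{\varphi,\lambda}$, for all $\lambda$ in the basis, define $g=g_\varphi\in G(\mathcal M)$. It is continuous in $\varphi$ and has a pole of bounded order.

Next we make this equivariant. Put
$$c_\varphi(z)=g_\varphi(z)^{-1}s^{-1}g_\varphi(\zeta z).$$
This normalizes $T$ and has image $w^{-1}$ in $W$. The ratio of $c_\varphi$ and $c_{\varphi_\gamma}$ is a cocycle for the $w$-twisted action of $\mathbf Z/m$ on
$$T(\mathcal M)=X_*(T)\otimes\big(z^{\mathbf Z}\times\mathbf C^*\times\exp(z\mathcal A_r)\big).$$
The last factor is a vector space. So the first cohomology is the same as for $T((z))$. It is the Galois cohomology of a torus over $\mathbf C((t))$, and it vanishes.

We may therefore arrange that $c_{\varphi_0}=c_{\varphi_\gamma}$. For nearby $\varphi$ the cocycle is the exponential of a small holomorphic cocycle, and averaging trivializes it continuously. After this correction, $\varphi\mapsto g_{\varphi_\gamma}g_\varphi^{-1}$ is a local section of $\mathcal E\to Y_r$. This proves (a).

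The displayed description of $T(\mathcal M)$ also shows that $\mathcal T\to T_\gamma$ is a weak equivalence. Both homotopy quotients in the lemma are thus equivalent to $(\mathcal T\times K^s)\backslash\!\backslash\mathcal E$. Shrinking $r$ induces weak equivalences on $\mathcal P$ and $\mathcal T$, hence on $\mathcal E$, hence on $Y_r$.

## 4. Harmonic maps and chains

**4.1.** For $\mathbf B\in Z$ define the *cone* $M_{\mathbf B}:\bar D_{r_0}\to\mathcal S$ by
$$M_{\mathbf B}(z)=k_je^{R\xi(z)^+}o\qquad(z\in\bar\Omega_j).$$
The two definitions agree on $\Lambda_j$, since there $k_{j+1}^{-1}k_j$ centralizes $\xi^+$. The cone depends continuously on $\mathbf B$. If $\mathbf B\in X$, then $M_{\mathbf B}(\zeta z)=sM_{\mathbf B}(z)$.

(a) *Let $\mathbf B\in X$ with $\delta(\mathbf B)=e^{-o(R)}$. For each $j$ there is $g\in G$ such that $d(M_{\mathbf B},ge^{R\xi}o)=o(R)$ near every point of $\Omega_j\cup\Lambda_j$.*

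Let $h\in G$ have least norm among the elements carrying $(B_0,\dot w_jB_0\dot w_j^{-1})$ to $(B_j,B_{j+1})$. This norm is a semi-algebraic function on $X$, bounded on each set $\delta\ge c$. So it is at most $C\delta^{-N}=e^{o(R)}$.

We have $h\in k_jB_0$ and $h\dot w_j\in k_{j+1}B_0$. Also $v_j^{-1}\xi$ equals $\xi^+$ on $\Omega_j$ and $w_j\xi^+$ on $\Omega_{j+1}$. So (a) follows from 2.1(b), with $g=h\dot v_j^{-1}$.

**Proposition 4.2.** *Let $\mathbf B\in X$ with $\delta(\mathbf B)=e^{-o(R)}$. Let $u$ be continuous on $\bar D_r$ and harmonic inside, with $d(u,M_{\mathbf B})=o(R)$ on the boundary. Then $d(u,M_{\mathbf B})=o(R)$ on $\bar D_r$, and the spectrum of $u$ tends locally uniformly in $D_r$ to $\chi(\eta)$.*

Put $f=d(u,M_{\mathbf B})/R$. These functions are uniformly bounded, since $d(u,o)$ is subharmonic. By 4.1(a) and 2.2(a), near each $z\neq0$ they are within $o(1)$ of subharmonic functions.

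Let $f^*(z)$ be the upper limit of $f(z')$ as $R\to\infty$ and $z'\to z$. It is bounded and subharmonic on the punctured open disc. Near a point of the boundary circle, compare the local subharmonic functions with harmonic measure. This shows that $f^*$ vanishes on that circle.

An isolated singularity of a bounded subharmonic function is removable. So $f^*=0$ on $\bar D_r\setminus\{0\}$. The maximum principle for $d(u,o)$ on small discs then gives $f\to0$ uniformly.

By 4.1(a) and Lemma 2.4, the spectrum converges on the punctured disc. By the maximum principle it converges near $0$ as well.

**4.3.** Fix $r<r_0$, and points $z_j\in D_r$ as in 1.2(a). Then $z_{j+p}=\zeta z_j$.

**Proposition.** *There are $c>0$ and $r''<r$ with the following property. Let $u\in\mathcal H_r(\varepsilon)$, where $\varepsilon\to0$ and $R\to\infty$. Then eventually the flag $B_j$ of each $u(z_j)$ is defined, and $\mathbf B=(B_j)$ satisfies:*

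(a) $\mathrm{dist}(\mathbf B,Z)\le e^{-cR}$;

(b) $\delta(\mathbf B)=e^{-o(R)}$;

(c) $d(u,M_{\mathrm{pr}(\mathbf B)})=o(R)$ *on* $\bar D_{r''}$.

By 2.3(a), $\mu(u(z_j))=R\xi(z_j)^++o(R)$ is regular, so the flags are defined. Let $r'$ be as in 1.2(a). By 2.3(b) and the Lipschitz bound,

(d) $d(u(z),k_je^{R\xi(z)^+}o)=o(R)$ uniformly for $z\in\bar\Omega_j\cap\bar D_{r'}$.

Apply (d) for $j$ and $j+1$ at the point of $\Lambda_j$ with $|z|=r'$. There $\alpha_i(\xi^+)>0$ for $i\notin J_j$. By 2.1(a), the equations of $Z$ hold up to an error $e^{-c'R}$, with $c'>0$ independent of the sequence. The Łojasiewicz inequality gives (a).

Choose $r''\le r'$ so that $|\alpha(\xi)|<c/2$ on $\bar D_{r''}$ for all roots $\alpha$. Let $\mathbf B'$ be a nearest point of $Z$ to $\mathbf B$, with representatives $k_j'$. By (d) and 2.1(b),

(e) $d(u,M_{\mathbf B'})=o(R)$ on $\bar D_{r''}$.

We prove that $\delta_j(\mathbf B')=e^{-o(R)}$. With $\lambda$ as in 1.3, consider
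$$f(z)=R^{-1}\log\|k'_je_\lambda\|_{u(z)}+\lambda(v_j^{-1}\xi(z)).$$
These functions are subharmonic and uniformly Lipschitz. By (e), they tend to $0$ on $\Omega_j\cap D_{r''}$.

The vector ${k'}_{j+1}^{-1}k'_je_\lambda$ lies in the simple module generated by $e_\lambda$ under the Levi subgroup of type $J_j$. Let $x_{\lambda'}$ be its weight components. The lowest weight of this module is $w_j\lambda$, and $\|x_{w_j\lambda}\|=\delta_j(\mathbf B')$. On $\Omega_{j+1}$ we have $\lambda(v_j^{-1}\xi)=(w_j\lambda)(\xi^+)$. So on $\Omega_{j+1}\cap D_{r''}$, (e) gives
$$f=\max_{\lambda'}\Big(R^{-1}\log\|x_{\lambda'}\|-(\lambda'-w_j\lambda)(\xi^+)\Big)+o(1).$$
For $\lambda'\ne w_j\lambda$ we have $(\lambda'-w_j\lambda)(\xi^+)>0$ there.

Suppose that $\delta_j(\mathbf B')\le e^{-c''R}$ along a subsequence, with $c''>0$. Then a limit of the functions $f$ is subharmonic, vanishes on one side of $\Lambda_j$, and is negative on the other side. This contradicts the maximum principle.

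Hence $\delta(\mathbf B')=e^{-o(R)}$. Since $\delta$ is Lipschitz, (b) follows. Now 1.5(a) applies and gives $\mathbf B'=\mathrm{pr}(\mathbf B)$. So (e) is (c).

**4.4.** By the proposition, there are $\varepsilon_0>0$ and $R_0$ such that, for all $R\ge R_0$, the map
$$\Theta:\mathcal H_r(\varepsilon_0)\to X,\qquad\Theta(u)=\mathrm{pr}(\mathbf B),$$
is defined and 4.3(a) holds. Its image lies in $X$ because $\mathbf B$ is fixed by $\sigma$. The map $\Theta$ is continuous and $K^s$-equivariant.

## 5. Proof of Theorem 0.3

**5.1.** Choose radii $r_0>r_1>\dots>r_9$. We apply 4.3 and 4.4 with $r=r_5$, and take for $r_6$ the resulting $r''$. Consider the $K^s$-equivariant map
$$b=\Theta U:Y_{r_4}\to\mathcal H_{r_5}(0)\to X.$$

(a) *For all large $R$, the map $b$ is a weak equivalence.*

Since $K^s\simeq Z_G(s)$, Theorem 0.3 follows from (a) and Lemma 3.3. We prove (a) in two steps.

**5.2.** *The map $b$ has a right inverse up to homotopy.*

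Let $X_c$ be a compact deformation retract of $X$, as in 1.5(b). For $\mathbf B\in X_c$, let $u_{\mathbf B}$ be the harmonic map on $\bar D_{r_1}$ with the same boundary values as $M_{\mathbf B}$. It is equivariant by uniqueness, and it depends continuously on $\mathbf B$.

Take $\varepsilon\le\varepsilon_0$ as given by Lemma 3.2 for the radii $r_3,r_4$ and $\varepsilon'=\varepsilon_0$. By 4.2, if $R$ is large then $u_{\mathbf B}\in\mathcal H_{r_2}(\varepsilon)$ for all $\mathbf B\in X_c$.

By 4.2 and 2.1(a), the flags of the points $u_{\mathbf B}(z_j)$ tend uniformly to $\mathbf B$. So for large $R$, the map $\mathbf B\mapsto\Theta(u_{\mathbf B})$ is homotopic to the inclusion $X_c\subset X$.

By Lemma 3.2, the map $\mathbf B\mapsto\Phi(u_{\mathbf B})\in\mathcal D_{r_3}(\varepsilon)$ is homotopic in $\mathcal D_{r_4}(\varepsilon_0)$ to a map $a:X_c\to Y_{r_4}$. Apply $\Theta U$ to this homotopy and use 3.1(a). We find that $ba$ is homotopic to the inclusion.

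**5.3.** *Let $k\ge0$, and let $(\varphi_q)$ be a family in $Y_{r_4}$ parametrized by $q\in S^k$. If $(b(\varphi_q))$ extends over the ball, so does $(\varphi_q)$.*

We first choose constants which do not depend on the family. Let $\varepsilon_2>0$ be given by Lemma 3.2 for the radii $r_8,r_9$ and $\varepsilon'=1$.

By 4.2, there is $\varepsilon_1>0$ such that the following holds for large $R$. Suppose that $\delta(\mathbf B)\ge e^{-\varepsilon_1R}$, and that an equivariant harmonic map on $\bar D_{r_6}$ is within $\varepsilon_1R$ of $M_{\mathbf B}$ on the boundary. Then its restriction lies in $\mathcal H_{r_7}(\varepsilon_2)$.

Put $u_q=U(\varphi_q)$ and $\mathbf B_q=b(\varphi_q)$. By 4.3, for all $R$ beyond a bound independent of the family, we have
$$\delta(\mathbf B_q)\ge e^{-\varepsilon_1R},\qquad d(u_q,M_{\mathbf B_q})\le\varepsilon_1R\ \text{ on }\bar D_{r_6}.$$
By 1.5(b), we can extend $(\mathbf B_q)$ over the ball within the set $\delta\ge e^{-\varepsilon_1R}$.

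Over this ball, use the cones $M_{\mathbf B_q}$ as boundary values on $|z|=r_6$. Attach a collar to the ball. Over the collar, interpolate along geodesics between the boundary values of $M_{\mathbf B_q}$ and those of $u_q$. The harmonic extensions form a family in $\mathcal H_{r_7}(\varepsilon_2)$ which extends $(u_q)$ over a ball.

Now apply $\Phi$, and then Lemma 3.2. By 3.1(a) and the last sentence of that lemma, $(\varphi_q)$ becomes null-homotopic in $Y_{r_9}$. By Lemma 3.3, it is null-homotopic in $Y_{r_4}$.

Thus $b$ is injective on components and on all homotopy groups. By 5.2 it is also surjective on them. This proves 5.1(a) and Theorem 0.3.

## 6. Proofs of 0.4, 0.5 and 0.6

**6.1.** We prove Theorem 0.4. A root valuation stratum is specified by $w$ and the integers $k_\alpha$. After truncation, its elements $\eta$ form the complement of finitely many hyperplanes in a complex vector space. This set is connected. So it is enough to compare $\eta$ with a nearby $\eta'$ in the same stratum. We use primes for the objects attached to $\eta'$.

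Call $\Omega_j$ *wide* if $\theta_{j-1}(0)\neq\theta_j(0)$. Between the middle rays of two consecutive wide regions, each $\alpha(\xi)$ changes sign at most once on a small circle. So the lengths of the intervening $w_j$ add up. Forgetting the other Borel subgroups is therefore an isomorphism of $X$ onto a variety $\bar X$ of chains indexed by the wide regions.

For $\eta'$ near $\eta$, the same rays give the same chambers, and the same statement about signs holds. So $X'\cong\bar X$ as well.

For $\eta'$ close enough to $\eta$, we have $Y'_{r_3}\subset\mathcal D_{r_3}(\varepsilon)$, with $\varepsilon$ as in 5.2. Lemma 3.2 gives a $K^s$-equivariant map $\psi:Y'_{r_3}\to Y_{r_4}$, which is equivariantly homotopic to restriction inside $\mathcal D_{r_4}(\varepsilon_0)$.

(a) *The map $\psi$ is a weak equivalence.*

The composition $b\psi$ is homotopic to the restriction of $\Theta U$ to $Y'_{r_3}$. By 5.1(a) for $\eta'$, together with 3.1(a) and 3.3, the map $\Theta'U$ is a weak equivalence on $Y'_{r_3}$ for large $R$. So it is enough to show that $\Theta U$ and $\Theta'U$ are homotopic as maps to $\bar X$.

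In a wide region, consider the path $\tau=1/2$ which ends at $z_j$. Along it, $|r\,d\alpha(\xi)/dr|\ge cr^{k_\alpha}$ for every root $\alpha$. So it is also a path as in 1.2 for $\eta'$, and near $0$ it lies in one region $\Omega'_{j'}$. Take a point $z$ on it very close to $0$. For $\eta'$ we then have $z\prec z_j$ and $z\prec z'_{j'}$.

By 2.3(b) and 2.1(a), the flags of $u(z_j)$ and $u(z'_{j'})$ are exponentially close to that of $u(z)$. Here $u=U(\varphi)$, and the estimate is uniform in $\varphi\in Y'_{r_3}$. By 4.3(a), the images of $\Theta(u)$ and $\Theta'(u)$ in $\bar X$ are exponentially close to each other.

By 4.3(b), we have $\delta'(\Theta'(u))=e^{-o(R)}$. As in 1.5(a), the tubular radius of the smooth variety $\bar X$ is bounded below by a constant times a power of $\delta'$. So projecting the segment between the two points onto $\bar X$ gives the required homotopy. This proves (a).

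It remains to remove the quotient. We may suppose that $\varepsilon_0$ is small. Then for $\varphi\in\mathcal D_{r_4}(\varepsilon_0)$, the function $\chi(\varphi)$ has a unique lift $\eta_\varphi$ near $\eta$ on the circle $|z|=r_4$.

Let $\hat{\mathcal E}$ be the space of pairs $(\varphi,g)$, where $g$ is a continuous map from this circle to $G$ satisfying
$$\mathrm{Ad}(g)\eta_\varphi=\varphi,\qquad g(\zeta z)=sg(z)c_{\varphi_\gamma}(z).$$
It is a $K^s$-equivariant principal bundle over $\mathcal D_{r_4}(\varepsilon_0)$. Its group $\hat{\mathcal T}$ consists of the continuous maps $\tau$ from the circle to $T$ with $\tau(\zeta z)=w\tau(z)$.

The homomorphism $\mathcal T\to\hat{\mathcal T}$ is a weak equivalence, by the description of $T(\mathcal M)$ in 3.3. So $g\mapsto g^{-1}g_{\varphi_\gamma}$ gives a weak equivalence from $\mathcal E$ to the restriction of $\hat{\mathcal E}$ to $Y_{r_4}$. Consequently
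$$Sp_\nu(\gamma)\simeq K^s\backslash\!\backslash(\hat{\mathcal E}|_{Y_{r_4}}).$$
The same holds for $\gamma'$ and $Y'_{r_4}$. Indeed, the vanishing of $H^1$ in 3.3 lets us take $c_{\varphi_{\gamma'}}=c_{\varphi_\gamma}$.

The map $\psi$ is equivariantly homotopic to restriction. So after passing to homotopy quotients it is covered by a map of principal bundles. By (a), that map is a weak equivalence. Theorem 0.4 follows.

**6.2.** We prove Corollary 0.5. Take $G=PGL_n$, and let $L$ be the fraction field of the completed local ring of the germ.

The space $Gr_{\gamma'}$ consists of the fractional ideals in $L$, modulo powers of $t$. It is a disjoint union of $n$ copies of the Jacobi factor. The group $T_{\gamma'}=L^*/\mathbf C((t))^*$ has $n$ contractible components, which permute these copies simply transitively. So the first assertion follows from 0.3(b).

If $t$ is a transversal coordinate, the Puiseux characteristic determines the root valuation stratum. The second assertion then follows from 6.1, where it was shown that $\mathfrak B_\beta(1)$ is constant on the stratum.

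**6.3.** We prove Corollary 0.6. Let $V$ be the inverse image of $B_0$ in $\mathfrak B_\beta$. Let $f:V\to T$ be the composition $V\to B_0\to T$. It is smooth by 1.4(a), and it is invariant under conjugation by $T$.

We have $G\backslash\!\backslash\mathcal Z_\beta\simeq T\backslash\!\backslash f^{-1}(1)$. For $s$ as in 0.3(a), the group $N$ acts simply transitively on $sN$ by conjugation. So $f^{-1}(s)\cong N\times\mathfrak B_\beta(s)$, equivariantly for $T$.

Stratify $V$ by the Schubert cell containing $B_1$. On a stratum, conjugate by the unique element of the appropriate $T$-stable subgroup of $N$ which moves $B_1$ to a $T$-fixed point. Then write $g=h\tau$ with $h\in N$ and $\tau\in T$. Since $\tau$ fixes $B_1$, the equations of the stratum do not involve $\tau$.

So $f$ is an equivariantly trivial fibration on each stratum. Therefore $Rf_!\mathbf Q$ has locally constant cohomology sheaves. The same is true after replacing $V$ by a finite-dimensional approximation of its homotopy quotient by $T$.

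The fibres are smooth. Poincaré duality now gives $H^*_T(f^{-1}(1))\cong H_T^*(f^{-1}(s))$, and the corollary follows from 0.3(a).
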